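\documentclass[letterpaper,11pt,leqno]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cP}{\mathcal P}
\newcommand{\ind}{\mathbf 1}
\newcommand{\al}{\alpha}
\newcommand{\eps}{\varepsilon}
\newcommand{\s}{\sigma}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\newcommand{\head}[1]{\par\medskip\noindent$\bullet$ \textbf{#1.} }
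\newcommand{\step}[1]{\par\smallskip\noindent\textbf{#1.} }

\begin{document}

\title[Maximal inequalities and Donsker theorems]
{Maximal inequalities for strongly mixing empirical processes\\
with applications to Donsker theorems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Donsker's theorem for the empirical distribution function of a
stationary sequence in $\R^d$ under the sole assumption that the strong
mixing coefficients $\al(k)$ are summable. No weaker rate is sufficient.
This closes the gap left by Rio's theorem, which requires
$\al(k)=O(k^{-a})$ with $a>1$. The result rests on an $L^2$ maximal
inequality that has no logarithmic loss.

The method applies to every class of functions with polynomial bracketing
numbers in a norm that controls variances. The mixing condition is then
the one needed for a single function, whatever the dimension of the
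class. In the theorem of Andrews and Pollard (1994), the required rate
grows with that dimension.

We follow the scheme of truncation, adjacent-block estimates and
restoration by which Milesis and Zheng reached the $L^2$ endpoint for
Gaussian subordination. Their Gaussian estimates are replaced by a
coupling, derived from Grothendieck's theorem, which makes strongly mixing
blocks $\rho$-mixing along a dyadic tree.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

Our subject is the empirical process of a stationary, strongly mixing
sequence. For one bounded function, summability of the mixing
coefficients gives the central limit theorem, as Ibragimov \cite{Ibr62}
showed. It is natural to ask whether the same condition gives the theorem
uniformly over half-lines, orthants or parametric families. To our
knowledge this has remained open even for half-lines. We answer the
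question for orthants in every dimension, and we obtain a general
bracketing theorem in which the mixing rate does not depend on the size
of the class. This improves the results of Rio \cite[Chapter~7]{Rio17},
B\"ucher \cite{Buc15}, and Andrews and Pollard \cite{AP94}.

Throughout, $(X_i)_{i\in\Z}$ is a strictly stationary sequence in a
standard Borel space, with marginal law $P$. We write $Pg=\int g\,dP$ and
\[
 S_m(g)=\sum_{i=1}^m\big(g(X_i)-Pg\big).
\]
For two $\s$-fields, $\al(\cA,\cB)$ is the supremum of
$|\PP(E\cap E')-\PP(E)\PP(E')|$ over $E\in\cA$ and $E'\in\cB$. The maximal
correlation $\rho(\cA,\cB)$ is the supremum of $\E[UV]$ over centered
$U\in L^2(\cA)$ and $V\in L^2(\cB)$ of norm at most one. Random elements
stand for the $\s$-fields they generate. We put
\[
 \al(k)=\al\big((X_i)_{i\le0},(X_i)_{i\ge k}\big),
 \qquad A=1+\sum_{k\ge1}\al(k).
\]
Monotonicity gives $k\al(k)\le A$. Constants $C$ depend only on their
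subscripts and may differ between occurrences.

\subsection{Maximal inequalities under strong mixing}

For independent real observations, the supremum of
$|S_n(\ind_{(-\infty,t]})|$ over $t$ has order $\sqrt n$ in $L^2$. Under
strong mixing, with a continuous marginal law, Rio
\cite[Chapter~7]{Rio17} proved
\begin{equation}\label{rio}
 \E\Big[\sup_t|S_n(\ind_{(-\infty,t]})|^2\Big]\le CAn\log^2(2n).
\end{equation}
The logarithm is of Rademacher--Menshov type. For every partition of the
line, the variances of the cells add up to at most $CAn$. Thus each of
about $\log n$ dyadic partitions receives the same bound. Higher moments
would make these bounds decay, but $A<\infty$ does not control any moment
of $S_n(g)/\sqrt n$ beyond the second.

Milesis and Zheng \cite{MZ26} met this obstacle for partial sums of
square-integrable functions of Gaussian variables. They truncate at
height $\sqrt n$, prove a mixed moment bound with a power gain for two
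adjacent blocks, and restore the discarded part in absolute value, using
that it is rarely present. We carry this idea over to empirical
processes. Our summands may be bounded, and the role of large values is
played by long runs of dependent observations. We therefore truncate
block sums.

\head{The framework}
A norm $\|\cdot\|_*$ on measurable functions, possibly infinite, is called
\emph{admissible with constant $\s\ge1$} if $|g|\le|g'|$ implies
$\|g\|_*\le\|g'\|_*$ and
\begin{equation}\label{adm}
 P|g|\le\|g\|_*,\qquad \Var S_m(g)\le\s^2m\|g\|_*^2\quad(m\ge1).
\end{equation}
There are two basic examples. Let $Q_g(u)=\inf\{t\ge0:P(|g|>t)\le u\}$ and
$\al^{-1}(u)=\min\{k\ge1:\al(k)\le u\}$. Rio's covariance inequality
\cite[Chapter~1]{Rio17},
\begin{equation}\label{riocov}
 |\Cov(f(X_0),g(X_k))|\le4\int_0^{\al(k)}Q_f(u)Q_g(u)\,du,
\end{equation}
shows that
\[
 \|g\|_\al=\Big(\int_0^1\al^{-1}(u)Q_g(u)^2\,du\Big)^{1/2}
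\]
is admissible with constant $\sqrt8$. Secondly, if $A<\infty$, then
Lemma~\ref{control} gives a finite measure $\nu$ such that the norm of
$L^2(\nu)$ is admissible.

An $\eps$-bracket is a set $\{f:l\le f\le u\}$ with $l,u$ measurable and
$\|u-l\|_*\le\eps$. Let $N(\eps)$ be the least number of $\eps$-brackets
that cover a class $\cF$ of measurable functions. We assume that, for
some $v\ge1$,
\begin{equation}\label{br}
 N(\eps)\le\eps^{-v},\qquad 0<\eps\le\tfrac12.
\end{equation}
Any polynomial bound on $N(\eps)$ takes this form after increasing $v$.

\begin{theorem}[\textsf{$L^2$ endpoint and $L^p$ maximal inequalities}]
\label{max}
Assume $A<\infty$. Let $\cF$ be a countable class of functions bounded by
one, which satisfies \eqref{br} for an admissible norm with constant
$\s\ge\sqrt A$. Put $M_n=\max_{m\le n}\sup_{f\in\cF}|S_m(f)|$. Then
\begin{equation}\label{l2}
 \E[M_n^2]\le C_v\s^2n,
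\end{equation}
and, for every $p\ge2$,
\begin{equation}\label{lp}
 \E[M_n^p]\le C_{v,p}\Big((\s^2n)^{p/2}+n\sum_{k=1}^nk^{p-2}\al(k)\Big).
\end{equation}
In particular, for every law $P$ on $\R^d$,
\begin{equation}\label{orth}
 \E\Big[\max_{m\le n}\sup_{t\in\R^d}|S_m(\ind_{(-\infty,t]})|^2\Big]
 \le C_dAn.
\end{equation}
\end{theorem}

\begin{remark}
(i) Inequality \eqref{orth} removes the logarithm from \eqref{rio}. It
also includes the maximum over time and needs no continuity of $P$.

(ii) The exponent $v$ enters only through the constants. A union bound
over brackets cannot give this, since each bracket would contribute its
own mixing error. In our proof a single exceptional event serves for all
functions.
\end{remark}

\head{Outline of the proof}
The argument has five steps.

\step{(S1) Factorization of the covariance}
By Grothendieck's theorem, two $\s$-fields with strong mixing coefficient
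$a$ have maximal correlation at most $\rho$ outside events of probability
$8a/\rho$.

\step{(S2) A dyadic coupling}
We cut the sample into blocks of length $q$, of order $\sqrt n$, and treat
odd and even blocks separately. Outside an event of probability
$O(n\al(q)/q)$, the blocks agree with new blocks having the same
individual laws. The two halves of any dyadic group of $2^s$ new blocks
have maximal correlation at most $2^{-s/2}$.

\step{(S3) Adjacent blocks}
For bounded functions of the new blocks, mixed moments of adjacent sums
gain a power at every dyadic scale. This gives maximal inequalities of
every order.

\step{(S4) Truncation and restoration}
At bracketing level $\eps$ we truncate block sums at height
$\s\eps\sqrt n$. The retained part is bounded by (S3). The discarded part
has small support and is restored in absolute value.

\step{(S5) From probability to moments}
The previous steps show that $M_n/(\s\sqrt n)$ is bounded in probability.
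A stopping argument then gives \eqref{lp}.

\smallskip
Several ingredients have a history. Grothendieck's inequality was used
for strong mixing by Dehling and Philipp \cite{DP82}. Conditions that
bound correlations up to a small exceptional probability were studied in
\cite{Bra81,BP86}. The doubling argument in (S3) is the usual one for
$\rho$-mixing sums \cite{Pel85,Sha95}, and the passage to the maximum is
that of \cite[Lemma~2.4]{MZ26}. The truncation rule in (S4) is
Ossiander's \cite{Oss87}, applied to coupled blocks as in \cite{DMR95}.
Step (S5) is a Hoffmann-J{\o}rgensen argument; compare the Ottaviani
inequality in \cite{Buc15}. We have not seen the coupling (S2) before.

\subsection{Donsker theorems}

For the empirical distribution function, the known sufficient conditions
have the form $\al(k)=O(k^{-a})$. Yoshihara \cite{Yos75} required $a>3$,
Shao and Yu \cite{SY96} required $a>1+\sqrt2$, and Rio
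\cite[Chapter~7]{Rio17} reached $a>1$ in every dimension. B\"ucher
\cite{Buc15} obtained the sequential version under Rio's condition.

For a general bounded class, Andrews and Pollard \cite{AP94} assume
\[
 \sum_{k\ge1}k^{Q-2}\al(k)^{\gamma/(Q+\gamma)}<\infty,\qquad
 \int_0^1\eps^{-\gamma/(2+\gamma)}N(\eps)^{1/Q}\,d\eps<\infty,
\]
with brackets in $L^2(P)$, for some even $Q$ and some $\gamma>0$. If
$N(\eps)\asymp\eps^{-v}$, this forces $Q>v$, so the rate must increase
with $v$. The refinement in \cite{BH05} retains such a trade-off.

Under the stronger assumption of absolute regularity there is no
trade-off \cite{AY94,DMR95}, because Berbee's lemma \cite{Ber79} replaces
the blocks by independent ones. Under strong mixing, a dimension-free
approximation by independent variables is impossible \cite{Deh83}. Step
(S2) asks for less than independence, and this turns out to be enough.

Weak convergence in $\ell^\infty$ is understood in the sense of
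\cite{vdVW96}. Write
\[
 \mathbb G_n(s,f)=n^{-1/2}S_{\lfloor ns\rfloor}(f),\qquad
 \Gamma(f,g)=\sum_{k\in\Z}\Cov(f(X_0),g(X_k)).
\]

\begin{theorem}[\textsf{Bracketing Donsker theorem}]\label{don}
Let $\cF$ satisfy \eqref{br} for some admissible norm. Suppose that
$|f|\le F$ for all $f\in\cF$, where $F\ge1$ is measurable, finite, and
$\|F\|_\al<\infty$. Then $\mathbb G_n$ converges weakly in
$\ell^\infty([0,1]\times\cF)$ to a tight centered Gaussian process with
covariance $(s\wedge s')\Gamma(f,g)$.
\end{theorem}

The condition $\|F\|_\al<\infty$ is that of Doukhan, Massart and Rio
\cite{DMR94} for the central limit theorem for the single function $F$.

\begin{corollary}[\textsf{Empirical distribution functions}]\label{edf}
Let $P$ be any law on $\R^d$ and assume $\sum_k\al(k)<\infty$. Then the
conclusion of Theorem~\ref{don} holds for
$\cF=\{\ind_{(-\infty,t]}:t\in\R^d\}$.
\end{corollary}

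\begin{corollary}[\textsf{Dimension-free mixing rates}]\label{rates}
The conclusion of Theorem~\ref{don} holds in each of the following cases.

\textup{(i)} For some $p\in(2,\infty)$, the class has an envelope in
$L^p(P)$ and polynomial bracketing numbers in $L^p(P)$, and
$\sum_kk^{2/(p-2)}\al(k)<\infty$.

\textup{(ii)} The class is uniformly bounded and has polynomial bracketing
numbers in $L^1(P)$, and $\al(k)=O(k^{-a})$ for some $a>1$.
\end{corollary}

The rate in Corollary~\ref{edf} is exact. Counterexamples of this kind
are known \cite{DMR94,Bra97}. We include a short one that covers all
nonsummable rates.

\begin{proposition}[\textsf{Necessity of summability}]\label{sharp}
Let $(a_k)$ be positive and nonincreasing, with $a_k\to0$ and
$\sum_ka_k=\infty$. There is a stationary sequence with uniform marginals
on $[0,1]$ such that $\al(k)\le a_k$ for all $k\ge1$ and
$n^{-1/2}S_n(\ind_{[0,1/2]})$ is not tight.
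\end{proposition}

\begin{remark}
Our constants depend on $v$, and we make no claim for superpolynomial
bracketing numbers. In that range the theorem of \cite{DMR95} for
absolutely regular sequences is not covered by ours.
\end{remark}

\head{Organization}
Section~\ref{aux} contains Steps (S1)--(S3). Section~\ref{chain} carries
out (S4), and Section~\ref{maxpf} completes the proof of
Theorem~\ref{max}. The Donsker theorems are proved in
Section~\ref{donpf}, and Proposition~\ref{sharp} in Appendix~\ref{app}.

\section{Auxiliary estimates}\label{aux}

Lemma~\ref{groth} has two uses. It gives the admissible norm of
Lemma~\ref{control} and the coupling of Proposition~\ref{couple}.
Lemma~\ref{adj} then bounds sums of functions of the coupled variables.

\subsection{Factorization of the covariance}

We use Grothendieck's theorem in the following form
\cite[Theorem~1.1]{Pis12}. If $\phi$ is a bounded bilinear form on a
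product $C(K)\times C(K')$ of real spaces, with $K,K'$ compact, then there
are probability measures $\lambda,\lambda'$ such that
\[
 |\phi(x,y)|\le2\|\phi\|\,\|x\|_{L^2(\lambda)}\|y\|_{L^2(\lambda')}
 \quad\text{for all }x,y.
\]

\begin{lemma}\label{groth}
For any two $\s$-fields there are nonnegative $u\in L^1(\cA)$ and
$w\in L^1(\cB)$, with $\E u\le1$ and $\E w\le1$, such that
\begin{equation}\label{fact}
 |\Cov(U,V)|\le8\al(\cA,\cB)\,\E[uU^2]^{1/2}\,\E[wV^2]^{1/2}
\end{equation}
for all $U\in L^\infty(\cA)$ and $V\in L^\infty(\cB)$.
\end{lemma}

\begin{proof}
Both $L^\infty$ spaces are isomorphic, as Banach algebras, to spaces
$C(K)$. On their product the covariance has norm at most $4\al(\cA,\cB)$
\cite{Ibr62}. Hence there are positive functionals $\lambda,\lambda'$ of
norm one with
\[
 |\Cov(U,V)|\le8\al(\cA,\cB)\,\lambda(U^2)^{1/2}\lambda'(V^2)^{1/2}.
\]
By the Yosida--Hewitt decomposition \cite{YH52}, we have
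$\lambda(U)=\E[uU]+\lambda_0(U)$ with $u\ge0$ and $\lambda_0\ge0$, and
there are events $E_k\in\cA$ with $\PP(E_k)\to0$ and
$\lambda_0(\ind_{E_k^c})=0$. Define $w$ and $E_k'$ from $\lambda'$ in the
same way. Apply the last display to $U\ind_{E_k^c}$ and
$V\ind_{(E_k')^c}$, and let $k\to\infty$.
\end{proof}

The next lemma is a strong mixing counterpart of Viennet's variance
inequality for absolutely regular sequences \cite{Vie97}.

\begin{lemma}[\textsf{A control measure}]\label{control}
If $A<\infty$, there is a measure $\nu$ of mass at most $2$ such that the
norm of $L^2(\nu)$ is admissible with constant $4\sqrt A$. On $\R^d$, the
indicators of orthants satisfy \eqref{br} in this norm, with $v$ depending
only on $d$.
\end{lemma}

\begin{proof}
Lemma~\ref{groth}, applied to $X_0$ and $X_k$, gives nonnegative functions
$u_k,w_k$ with $Pu_k\le1$ and $Pw_k\le1$ such that, for bounded $g$,
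\[
 |\Cov(g(X_0),g(X_k))|\le4\al(k)P\big((u_k+w_k)g^2\big).
\]
Put $h=1+8\sum_{k\ge1}\al(k)(u_k+w_k)$. Then $Ph\le16A$ and
$\Var S_m(g)\le mP(hg^2)$. This inequality extends to unbounded $g$ by
truncation. Take $d\nu=(1+h/(16A))\,dP$.

For each coordinate $c\le d$, choose
$-\infty=t^c_0<\dots<t^c_{K_c}=\infty$, with $K_c\le3d/\eps^2$, such that
every open slab $\{t^c_{i-1}<x_c<t^c_i\}$ has $\nu$-measure at most
$\eps^2/d$. If $t^c_{i_c-1}\le t_c<t^c_{i_c}$ for all $c$, then
\[
 \prod_c\ind_{\{x_c\le t^c_{i_c-1}\}}\le\ind_{(-\infty,t]}(x)
 \le\prod_c\ind_{\{x_c<t^c_{i_c}\}}.
\]
The two bounds differ only on a union of $d$ open slabs. Hence
$N(\eps)\le(3d/\eps^2)^d$.
\end{proof}

\subsection{A coupling along the dyadic tree}

All random elements here take values in standard Borel spaces, and we
enlarge the probability space when needed.

\begin{lemma}[\textsf{One cut}]\label{swap}
Suppose $\al(U,V)\le a$, and let $\rho_0>0$. There are $U'$ with the law
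of $U$ and $V'$ with the law of $V$ such that
\[
 \rho(U',V')\le\rho_0,\qquad
 \PP\big((U',V')\ne(U,V)\big)\le32a/\rho_0.
\]
\end{lemma}

\begin{proof}
We may assume $a>0$. Write the weights of Lemma~\ref{groth} as $u(U)$ and
$w(V)$, and set
\[
 G=\{u\le\rho_0/(8a)\},\qquad H=\{w\le\rho_0/(8a)\}.
\]
By Markov's inequality, $\PP(U\notin G)$ and $\PP(V\notin H)$ are at most
$8a/\rho_0$. By \eqref{fact} and truncation,
\begin{equation}\label{offset}
 |\Cov(\varphi(U),\psi(V))|\le\rho_0\|\varphi(U)\|_2\|\psi(V)\|_2
\end{equation}
whenever $\varphi$ vanishes outside $G$ and $\psi$ vanishes outside $H$.

Let $U^*$ and $V^*$ be copies of $U$ and $V$, independent of each other
and of $(U,V)$. Put $U'=U$ if both $U$ and $U^*$ lie in $G$, and $U'=U^*$
otherwise. Define $V'$ likewise from $H$. The pair $(U,U^*)$ is
exchangeable, so $U'$ has the law of $U$, and the same holds for $V'$.
Moreover, $(U',V')\ne(U,V)$ has probability at most $4\cdot8a/\rho_0$.

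Let $f(U')$ and $g(V')$ be centered and square integrable. Put
$\varphi(U)=\E[f(U')\mid U]$ and $\psi(V)=\E[g(V')\mid V]$. These variables
are centered, and conditioning does not increase $L^2$ norms. On
$\{U\notin G\}$ we have $U'=U^*$, so $\varphi(U)=\E f(U^*)=0$ there.
Similarly, $\psi$ vanishes outside $H$. Since $U^*$ and $V^*$ are
independent,
\[
 \E[f(U')g(V')]=\E[\varphi(U)\psi(V)].
\]
Now \eqref{offset} gives $\rho(U',V')\le\rho_0$.
\end{proof}

Let $r$ be a power of two. The dyadic intervals of $\{1,\dots,r\}$ are the
sets $\{j2^s+1,\dots,(j+1)2^s\}$ that it contains. If such an interval $D$
has $|D|\ge2$, we denote its left and right halves by $D^-$ and $D^+$.

\begin{proposition}[\textsf{Dyadic coupling}]\label{couple}
Suppose that $\al((Z_b)_{b\le k},(Z_b)_{k<b\le r})\le a$ for $1\le k<r$.
There are $Z_1',\dots,Z_r'$ such that each $Z_b'$ has the law of $Z_b$,
\begin{equation}\label{tree}
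 \rho\big((Z'_b)_{b\in D^-},(Z'_b)_{b\in D^+}\big)\le|D|^{-1/2}
 \quad\text{for every dyadic $D$ with }|D|\ge2,
\end{equation}
and $\PP(Z_b'\ne Z_b\text{ for some }b)\le80ra$.
\end{proposition}

\begin{proof}
We show by induction on $r$ that $(Z'_b)$ can be obtained from $(Z_b)$ by
a Markov kernel, with failure probability at most
$\sum_{|D|\ge2}32a|D|^{1/2}$. For $r=1$ take $Z_1'=Z_1$.

For $r\ge2$, apply Lemma~\ref{swap} with $\rho_0=r^{-1/2}$ to the two
halves $U,V$ of the sequence. The resulting vector $U'$ has the same
joint law as the left half, and $V'$ has the same joint law as the right
half. The induction hypothesis therefore provides a kernel for each of
them. Apply these two kernels with independent randomizations, obtaining
$U''$ and $V''$.

The one-block laws, and \eqref{tree} for the proper subintervals, follow
from the induction hypothesis. For centered functions of $U''$ and $V''$,
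\[
 \E[f(U'')g(V'')]=\E\big[\E[f(U'')\mid U']\,\E[g(V'')\mid V']\big].
\]
Thus $\rho(U'',V'')\le\rho(U',V')\le r^{-1/2}$. The failure probabilities
add, which completes the induction. Their total is at most
$32ar\sum_{s\ge1}2^{-s/2}\le80ar$.
\end{proof}

\subsection{A maximal estimate from adjacent blocks}

\begin{lemma}[\textsf{Adjacent-block maximal lemma}]\label{adj}
Let $(Z'_b)_{b\le r}$ satisfy \eqref{tree}. Let $\xi_b$ be a centered
function of $Z'_b$, with $|\xi_b|\le\mu$ and $\E[\xi_b^2]\le\mu^2/r$. Then,
for every even integer $p\ge4$,
\[
 \Big\|\max_{k\le r}\Big|\sum_{b\le k}\xi_b\Big|\Big\|_p\le C_p\,\mu.
\]
\end{lemma}

\begin{proof}
Normalize $\mu=1$. Write $T_D=\sum_{b\in D}\xi_b$ and $x_s=2^s/r$.

\step{Step 1: Moments of dyadic sums}
We claim that, for every real $p\ge2$ and every dyadic $D$ with $|D|=2^s$,
\begin{equation}\label{mom}
 \E|T_D|^p\le C_px_s.
\end{equation}
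Since $|y|^k\le y^2+|y|^p$ for $2\le k\le p$, it suffices to treat even
$p$. We use induction on $p$.

Let $s\ge1$, $U=T_{D^-}$ and $V=T_{D^+}$. On functions of
$(Z'_b)_{b\in D^+}$, consider the operator
$g\mapsto\E[g\mid(Z'_b)_{b\in D^-}]-\E g$. It has norm at most $2^{-s/2}$
on $L^2$, and at most $2$ on $L^1$ and $L^\infty$. By the Riesz--Thorin
theorem, its norm on $L^{p/(p-k)}$ is at most $2\cdot2^{-s/p}$ for
$1\le k\le p-1$; compare \cite{BB85}. Therefore
\[
 |\Cov(U^k,V^{p-k})|\le2\cdot2^{-s/p}\|U\|_p^k\|V\|_p^{p-k}.
\]
The product $\E[U^k]\,\E[V^{p-k}]$ vanishes when $k=1$ or $k=p-1$. For the
other values of $k$ it is at most $C_px_s^2$ in absolute value, by the
induction hypothesis.

Let $m_s=\max_{|D|=2^s}\E[T_D^p]/x_s$. The hypotheses give $m_0\le1$, and
expanding $(U+V)^p$ gives
\[
 m_s\le\big(1+2^p\,2^{-s/p}\big)m_{s-1}+C_px_s.
\]
The sums $\sum_s2^{-s/p}$ and $\sum_{2^s\le r}x_s$ are bounded uniformly
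in $r$. Hence $m_s\le C_p$, which is \eqref{mom}.

\step{Step 2: Reduction to adjacent halves}
Put $z_D=\min\{|T_{D^-}|,|T_{D^+}|\}$. We recall from the proof of
\cite[Lemma~2.4]{MZ26} that
\begin{equation}\label{cut}
 \max_{k\le r}\Big|\sum_{b\le k}\xi_b\Big|
 \le|T_{\{1,\dots,r\}}|+\sum_{s\ge1}\max_{|D|=2^s}z_D.
\end{equation}
To see this, cut $D$ into two consecutive pieces, possibly empty, and take
the smaller of their two absolute sums. Let $R(D)$ be the largest value
over all cuts. The inequality
\[
 \min\{|a|,|b+c|\}\le\min\{|a|,|b|\}+\min\{|a+b|,|c|\}
\]
gives $R(D)\le z_D+\max\{R(D^-),R(D^+)\}$, and $R$ vanishes on singletons.
The left side of \eqref{cut} is at most
$|T_{\{1,\dots,r\}}|+R(\{1,\dots,r\})$, so \eqref{cut} follows by
iteration.

\step{Step 3: The gain at each scale}
For $|D|=2^s$ and $p\ge4$, \eqref{tree} and \eqref{mom} give
\begin{align*}
 \E[z_D^p]\le\E\big[|U|^{p/2}|V|^{p/2}\big]
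 &\le\E|U|^{p/2}\,\E|V|^{p/2}+2^{-s/2}\big(\E|U|^p\,\E|V|^p\big)^{1/2}\\
 &\le C_p\big(x_s^2+2^{-s/2}x_s\big).
\end{align*}
There are $1/x_s$ intervals of this length. Hence
\[
 \Big\|\max_{|D|=2^s}z_D\Big\|_p\le C_p\big(x_s^{1/p}+2^{-s/(2p)}\big).
\]
The first term decays away from the largest scale, and the second away
from the smallest. Their sum over $s$ is bounded uniformly in $r$.
Together with \eqref{mom} and \eqref{cut}, this proves the lemma.
\end{proof}

\section{Truncation and restoration}\label{chain}

In this section $\cF$ has a measurable envelope $F\ge1$ and satisfies
\eqref{br} for an admissible norm with constant $\s$. Put
$\eps_j=2^{-2^j}$ for $j\ge0$, so that $\eps_j=\eps_{j-1}^2$. This rapid
decay keeps the following nested partitions of polynomial size.

For each $j$, cover $\cF$ by at most $\eps_j^{-v}$ brackets of size
$\eps_j$, and assign to each $f$ one bracket $[l_jf,u_jf]$ containing it.
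Let $\cP_j$ be the partition of $\cF$ according to the brackets assigned
at levels $0,\dots,j$. These partitions are nested, and
\begin{equation}\label{card}
 |\cP_j|\le\prod_{i\le j}\eps_i^{-v}\le\eps_j^{-2v}.
\end{equation}
Choose one element in each cell, and let $\pi_jf$ be the element chosen in
the cell of $f$. Set
\[
 \Delta_jf=\min\Big\{2F,\ \min_{i\le j}(u_if-l_if)\Big\}.
\]
This function depends only on the cell of $f$ in $\cP_j$, and
\begin{equation}\label{delta}
 |f-\pi_jf|\le\Delta_jf,\quad |\pi_{j+1}f-\pi_jf|\le\Delta_jf,\quad
 \Delta_{j+1}f\le\Delta_jf,\quad \|\Delta_jf\|_*\le\eps_j.
\end{equation}

\begin{proposition}[\textsf{Uniform approximation}]\label{approx}
Let $J\ge0$ and $1\le q\le n$ be integers, and let $M\ge1$ satisfy
\begin{equation}\label{qM}
 2qM\le\s\eps_J\sqrt n.
\end{equation}
On an extension of the probability space there is a random variable $W$,
with $\|W\|_2\le C_v\s\sqrt{n\eps_J}$, such that
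\[
 \max_{m\le n}\sup_{f\in\cF}
 \big|S_m\big((f-\pi_Jf)\ind_{\{F\le M\}}\big)\big|\le W
\]
outside an event of probability at most $160\,n\al(q)/q$.
\end{proposition}

\begin{proof}
Multiply $f$, $\pi_jf$ and $\Delta_jf$ by $\ind_{\{F\le M\}}$, and keep the
same notation. Then \eqref{delta} still holds, and $\Delta_jf\le2M$. Put
$\mu_j=\s\eps_j\sqrt n$. By \eqref{adm} and \eqref{qM},
\begin{equation}\label{drift}
 qP(\Delta_jf)\le q\eps_j\le\mu_j/2.
\end{equation}

\step{Step 1: Blocks and coupling}
Let $r$ be the least power of two with $2rq\ge n$. Then $rq\le n$. Divide
$\{1,\dots,2rq\}$ into $2r$ consecutive blocks of length $q$. The $r$ odd
blocks of observations satisfy the hypothesis of
Proposition~\ref{couple} with $a=\al(q)$, and so do the $r$ even blocks.
Couple both sequences. Outside an event of probability at most
$160r\al(q)$, all blocks agree with their replacements.

The set $\{1,\dots,m\}$ consists of an initial run of odd blocks, an
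initial run of even blocks, and fewer than $q$ further indices. Those
further indices contribute at most $4qM\le2\mu_J$ to $S_m(f-\pi_Jf)$. It
is therefore enough to treat one coupled sequence $Z_1',\dots,Z_r'$.

Let $T_b(g)$ be the sum of $g$ over the $q$ observations in $Z_b'$, and put
$Y_b(g)=T_b(g)-qPg$. Each $Z'_b$ has the law of $(X_1,\dots,X_q)$. Thus
$Y_b(g)$ is centered, and \eqref{adm} gives
\begin{equation}\label{var}
 \E[Y_b(g)^2]\le\s^2q\eps_j^2\le\mu_j^2/r
 \quad\text{whenever }\|g\|_*\le\eps_j.
\end{equation}
We have to bound $\max_{k\le r}\sup_f|\sum_{b\le k}Y_b(f-\pi_Jf)|$.

\step{Step 2: Truncation}
Choose $\ell>J$ with $\sqrt n\,\eps_{\ell-1}\le\s$. Let $\tau=\tau_b(f)$ be
the first $j\in(J,\ell)$ with $T_b(\Delta_jf)>\mu_j$, and let $\tau=\ell$
if there is no such $j$. The events $\{\tau\ge j\}$ and $\{\tau=j\}$ depend
only on $Z_b'$ and on the cell of $f$ in $\cP_j$. Since
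$T_b(\Delta_Jf)\le2qM\le\mu_J$, for $J<j\le\ell$ we have
\begin{equation}\label{stop}
 T_b(\Delta_{j-1}f)\le\mu_{j-1}\quad\text{on }\{\tau\ge j\}.
\end{equation}
Define
\[
 \xi_b^j=Y_b(\pi_jf-\pi_{j-1}f)\ind_{\{\tau\ge j\}},\qquad
 \zeta_b^j=Y_b(f-\pi_jf)\ind_{\{\tau=j\}}.
\]
The sum of all these variables over $J<j\le\ell$ is $Y_b(f-\pi_Jf)$, which
is centered. Hence
\begin{equation}\label{dec}
 Y_b(f-\pi_Jf)=\sum_{j=J+1}^\ell(\xi_b^j-\E\xi_b^j)
 +\sum_{j=J+1}^\ell(\zeta_b^j-\E\zeta_b^j).
\end{equation}
By \eqref{delta} and \eqref{drift}--\eqref{stop},
\begin{equation}\label{xi}
 |\xi_b^j|\le2\mu_{j-1},\qquad \E[(\xi_b^j)^2]\le\mu_{j-1}^2/r.
\end{equation}

\step{Step 3: Restoration}
The variable $\zeta_b^j$ depends on $f$ itself, so we pass to its absolute
value:
\[
 |\zeta_b^j|\le\eta_b^j
 :=\big(T_b(\Delta_jf)+qP(\Delta_jf)\big)\ind_{\{\tau=j\}}.
\]
The majorant depends on $f$ only through its cell in $\cP_j$. By
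\eqref{delta}, \eqref{drift} and \eqref{stop}, it is at most $2\mu_{j-1}$.

It is no longer centered, but its small support keeps its mean small. Let
$j<\ell$ and $Y=Y_b(\Delta_jf)$. On $\{\tau=j\}$, \eqref{drift} gives
$Y>\mu_j/2\ge qP(\Delta_jf)$. Thus
\[
 \eta_b^j=\big(Y+2qP(\Delta_jf)\big)\ind_{\{\tau=j\}}
 \le3Y\ind_{\{\tau=j\}}\le6Y^2/\mu_j,
\]
and $\E\eta_b^j\le6\mu_j/r$ by \eqref{var}. For $j=\ell$, the choice of
$\ell$ gives
\[
 \E\eta_b^\ell\le2q\eps_\ell\le2n\eps_{\ell-1}^2/r\le2\mu_{\ell-1}/r.
\]
In all cases, therefore,
\begin{equation}\label{eta}
 0\le\eta_b^j\le2\mu_{j-1},\qquad \E\eta_b^j\le6\mu_{j-1}/r,\qquad
 \E[(\eta_b^j)^2]\le12\mu_{j-1}^2/r.
\end{equation}
For every $k\le r$ it follows that
\begin{equation}\label{rest}
 \Big|\sum_{b\le k}(\zeta_b^j-\E\zeta_b^j)\Big|
 \le\sum_{b\le r}(\eta_b^j+\E\eta_b^j)
 \le\Big|\sum_{b\le r}(\eta_b^j-\E\eta_b^j)\Big|+12\mu_{j-1}.
\end{equation}

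\step{Step 4: Summation over the levels}
Let $p$ be the least even integer with $p\ge8v$. Put
\[
 W_j=\max_{\text{cells of }\cP_j}\Big(
 \max_{k\le r}\Big|\sum_{b\le k}(\xi_b^j-\E\xi_b^j)\Big|
 +\Big|\sum_{b\le r}(\eta_b^j-\E\eta_b^j)\Big|\Big)+12\mu_{j-1}.
\]
By \eqref{xi} and \eqref{eta}, Lemma~\ref{adj} applies to both sums with
$\mu=4\mu_{j-1}$. By \eqref{card} there are at most $\eps_{j-1}^{-4v}$
cells. Hence
\[
 \|W_j\|_2\le\|W_j\|_p\le C_v\eps_{j-1}^{-4v/p}\mu_{j-1}
 \le C_v\s\sqrt{n\eps_{j-1}}.
\]
By \eqref{dec} and \eqref{rest}, the maximum at the end of Step~1 is at
most $\sum_{j=J+1}^\ell W_j$. This sum has $L^2$ norm at most
$C_v\s\sqrt{n\eps_J}$. Take $W$ to be $2\mu_J$ plus the two such sums for
the odd and even blocks.
\end{proof}

\section{Proof of the maximal inequalities}\label{maxpf}

We use the scalar maximal inequality \cite[Chapter~3]{Rio17}: if
$|g|\le1$, then
\begin{equation}\label{scalar}
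 \E\Big[\max_{m\le n}|S_m(g)|^2\Big]\le CAn.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{max}]
\head{A bound in probability}
We first show that for each $\delta>0$ there is $K=K(v,\delta)\ge1$ with
\begin{equation}\label{prob}
 \PP(M_n>K\s\sqrt n)\le\delta\qquad(n\ge1).
\end{equation}
Let $\kappa\ge8$ and $q=\lfloor\kappa\s\sqrt n/4\rfloor$, so that
$q\ge\kappa\s\sqrt n/8$. If $q>n$, then $M_n\le2n\le\kappa\s\sqrt n$.

Suppose $q\le n$. The norm is also admissible with constant $\kappa\s$.
Apply Proposition~\ref{approx} with this constant, with $J=0$, and with
$F=M=1$. The exceptional event has probability at most
\[
 160\,n\al(q)/q\le160\,nA/q^2\le160\cdot64/\kappa^2.
\]
Choose $\kappa$ so that this is at most $\delta/2$. Outside the
exceptional event,
\[
 M_n\le W+\max_{f\in\cF}\max_{m\le n}|S_m(\pi_0f)|.
\]
There are at most $4^v$ functions $\pi_0f$. By \eqref{scalar}, the right
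side has $L^2$ norm at most $C_v\kappa\s\sqrt n$. Chebyshev's inequality
proves \eqref{prob}.

\head{From probability to moments}
For every integer $q\ge1$ we claim that
\begin{equation}\label{hj}
 \PP(M_n>8q)\le\PP(M_n>q)^2+\frac nq\,\al(q)\ind_{\{q<n\}}.
\end{equation}
Let $\theta$ be the first $m$ with $\sup_f|S_m(f)|>q$. For $1\le b<n/q$,
put
\begin{align*}
 E_b&=\{(b-1)q<\theta\le bq\},\\
 E_b'&=\Big\{\max_{(b+1)q<m\le n}\sup_f|S_m(f)-S_{(b+1)q}(f)|>q\Big\},
\end{align*}
where $E_b'$ is empty if $(b+1)q\ge n$. Every summand is bounded by $2$.
Hence, if $(b-1)q<\theta\le bq$, then $\sup_f|S_m(f)|\le5q$ for all
$m\le(b+1)q$. It follows that
$\{M_n>8q\}\subset\bigcup_b(E_b\cap E_b')$. By mixing and stationarity,
\[
 \PP(E_b\cap E_b')\le\PP(E_b)\,\PP(M_n>q)+\al(q).
\]
The events $E_b$ are disjoint and contained in $\{M_n>q\}$. Summing over
$b$ gives \eqref{hj}.

Take $\delta=8^{-p}/2$ in \eqref{prob}. Put $q_0=\lceil K\s\sqrt n\rceil$,
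$q_i=8^iq_0$ and $y_i=q_i^p\,\PP(M_n>q_i)$. Only finitely many $y_i$ are
nonzero, and \eqref{hj} gives
\[
 y_{i+1}\le\tfrac12y_i+8^pn\,q_i^{p-1}\al(q_i)\ind_{\{q_i<n\}}.
\]
Since $\al$ is nonincreasing,
\[
 q_i^{p-1}\al(q_i)\le2^{p-1}\sum_{q_i/2<k\le q_i}k^{p-2}\al(k),
\]
and these ranges of $k$ are disjoint. Consequently,
\[
 \E[M_n^p]\le q_0^p+8^p\sum_{i\ge0}y_i
 \le C_p\Big(q_0^p+n\sum_{k\le n}k^{p-2}\al(k)\Big).
\]
This is \eqref{lp}. For $p=2$ it gives \eqref{l2}, because $A\le\s^2$.

Finally, the supremum in \eqref{orth} may be restricted to rational $t$,
by right continuity. Thus \eqref{orth} follows from \eqref{l2} and
Lemma~\ref{control}.
\end{proof}

\section{Proofs of the Donsker theorems}\label{donpf}

We combine Proposition~\ref{approx} with the scalar invariance principle
(\cite{DMR94}; see also \cite[Chapter~4]{Rio17}). It states that, for a
strongly mixing sequence and $\|g\|_\al<\infty$, the process
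$\mathbb G_n(\cdot,g)$ converges in law to $\Gamma(g,g)^{1/2}$ times a
standard Brownian motion.

\begin{proof}[Proof of Theorem~\ref{don}]
Since $F\ge1$, we have $A\le\|F\|_\al^2<\infty$. By \eqref{riocov}, the
series defining $\Gamma$ converges absolutely on the linear span of $\cF$.

\head{Finite-dimensional distributions}
The scalar theorem applies to every linear combination of elements of
$\cF$. By the Cram\'er--Wold device, the vector of increments of finitely
many functions over one time interval has the required Gaussian limit.
Increments over disjoint intervals are asymptotically independent.
Indeed, deleting $\lfloor\sqrt n\rfloor$ terms from each interval changes
the normalized sums by $o(1)$ in $L^2$, by \eqref{riocov}, and
$\al(\lfloor\sqrt n\rfloor)\to0$. This identifies the finite-dimensional
limits.

\head{Choice of the block length}
Fix $J$ and put $c=\s\eps_J/2$, $Q=Q_F$ and $R=\al^{-1}Q$. The function
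$R$ is finite and nonincreasing on $(0,1)$, and $RQ$ is integrable. For
large $n$ let
\[
 u_n=\inf\{u\in(0,1):R(u)\le c\sqrt n\},\qquad t_n=u_n+1/n.
\]
Then $t_n\to0$ and $R(t_n)\le c\sqrt n$. Since $R>c\sqrt n$ on $(0,u_n)$,
\begin{equation}\label{tail}
 \sqrt n\int_0^{t_n}Q\le\frac1c\int_0^{u_n}RQ
 +\Big(\int_0^{1/n}Q^2\Big)^{1/2}\longrightarrow0.
\end{equation}
Take $M=Q(t_n)\ge1$ and $q=\lfloor c\sqrt n/M\rfloor$. Then \eqref{qM}
holds, and $q\le n$ for large $n$. Moreover $q\ge\al^{-1}(t_n)\ge1$, so
$\al(q)\le t_n$. By \eqref{tail},
\[
 \frac{n\al(q)}q\le\frac2c\sqrt n\,t_nQ(t_n)\longrightarrow0,
 \qquad
 \sqrt n\,P\big(F\ind_{\{F>M\}}\big)\le\sqrt n\int_0^{t_n}Q
 \longrightarrow0.
\]

\head{Tightness}
Uniformly in $m\le n$ and $f\in\cF$,
\[
 \big|S_m\big((f-\pi_Jf)\ind_{\{F>M\}}\big)\big|
 \le2\sum_{i\le n}\big(F\ind_{\{F>M\}}\big)(X_i)
 +2nP\big(F\ind_{\{F>M\}}\big).
\]
The right side has expectation $o(\sqrt n)$. Proposition~\ref{approx} and
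Chebyshev's inequality now give, in outer probability,
\begin{equation}\label{equi}
 \limsup_{n\to\infty}\PP^*\Big(\sup_{s,f}
 |\mathbb G_n(s,f)-\mathbb G_n(s,\pi_Jf)|>\eps_J^{1/4}\Big)
 \le C_v\s^2\eps_J^{1/2}.
\end{equation}
For fixed $J$ there are finitely many processes
$\mathbb G_n(\cdot,\pi_Jf)$, and each has a continuous limit.

Partition $[0,1]\times\cF$ into products of short time intervals and cells
of $\cP_J$. Choose first $J$ large, and then the time intervals short. By
\eqref{equi}, the oscillations of $\mathbb G_n$ on these products are then
uniformly small, with probability close to one for large $n$. This is the
criterion for asymptotic tightness in \cite[Theorem~1.5.6]{vdVW96}.
Together with the finite-dimensional convergence, it proves the theorem
by \cite[Theorem~1.5.4]{vdVW96}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{edf}]
Take $F=1$, so that $\|F\|_\al^2=A<\infty$, and use the norm of
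Lemma~\ref{control}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{rates}]
The series in (i) converges exactly when $\al^{-1}\in L^{p/(p-2)}(0,1)$.
By H\"older's inequality, $\|g\|_\al$ is then bounded by a constant times
$\|g\|_{L^p(P)}$. Thus the norm of $L^p(P)$ is admissible, and every
envelope $F\ge1$ in $L^p(P)$ satisfies $\|F\|_\al<\infty$.
Theorem~\ref{don} applies.

In case (ii), choose $p$ with $2/(p-2)<a-1$. If $|f|\le B$ on $\cF$, the
brackets may be taken with values in $[-B,B]$. Then
$P(u-l)^p\le(2B)^{p-1}P(u-l)$, so the bracketing numbers in $L^p(P)$ are
polynomial as well. Now apply (i).
\end{proof}

\appendix
\section{A sequence with a nonsummable rate}\label{app}

\begin{proof}[Proof of Proposition~\ref{sharp}]
Let $c=\min\{1/3,1/(4a_1)\}$. For $i\in\Z$ and $l\ge1$, declare the
interval $\{i,\dots,i+l\}$ open with probability
\[
 p_l=\frac{c\,(a_l-a_{l+1})}{l+1},
\]
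independently of the other intervals. Declare all singletons open. Attach
to the intervals independent uniform variables $U_I$, independent of which
intervals are open.

The expected number of open intervals containing $0$, other than $\{0\}$,
is $ca_1\le1/4$. We may therefore define $I(i)$ as the longest open
interval containing $i$, taking the leftmost one in case of a tie. Put
$X_i=U_{I(i)}$. This sequence is stationary and has uniform marginals.

For $k\ge1$, the expected number of open intervals containing both $0$ and
$k$ is
\[
 b_k=\sum_{l\ge k}(l-k+1)p_l\le ca_k.
\]
If all intervals containing both $0$ and $k$ are declared closed, then
$(X_i)_{i\le0}$ and $(X_i)_{i\ge k}$ become independent. This modification
changes the sequence with probability at most $b_k$. Hence
$\al(k)\le3b_k\le a_k$.

We have $I(0)=I(k)$ whenever some interval containing both points is open
and no other interval of two or more points containing either of them is
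open. Thus $\PP(I(0)=I(k))\ge b_k/2$. Moreover,
\[
 \sum_{k\ge1}b_k=\frac c2\sum_{l\ge1}l\,(a_l-a_{l+1})
 =\frac c2\sum_{k\ge1}a_k=\infty.
\]
Let $N_I$ be the number of $i\in\{1,\dots,n\}$ with $I(i)=I$. Then
$\sum_IN_I^2$ counts the pairs $i,j\le n$ with $I(i)=I(j)$. The open
intervals, listed by left endpoint, form an i.i.d.\ sequence. The ergodic
theorem therefore gives, almost surely and for every $K$,
\[
 \liminf_{n\to\infty}\frac1n\sum_IN_I^2\ge\sum_{k\le K}\PP(I(0)=I(k)).
\]
Hence $n^{-1}\sum_IN_I^2\to\infty$ almost surely.

Given the open intervals, $2S_n(\ind_{[0,1/2]})$ is a sum of the numbers
$N_I$ with independent symmetric signs. By the Paley--Zygmund inequality,
its square is at least $\frac12\sum_IN_I^2$ with conditional probability
at least $1/12$. So $n^{-1/2}S_n(\ind_{[0,1/2]})$ is not tight.
\end{proof}

\end{document}
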